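# Hardness of Approaching the Shannon Limit for Processes with Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** On memoryless channels and sources, polar codes come within $\epsilon$ of the Shannon limit at a cost polynomial in $1/\epsilon$. Polarization stays fast under finite-state memory, but it has not been known whether this guarantee survives as well. We show that, under standard complexity assumptions, it fails for every kind of code. We construct a fixed channel with one symbol of intersymbol interference on which no encoder of size $\mathrm{poly}(1/\epsilon)$ comes within $\epsilon$ of capacity, unless the polynomial hierarchy collapses. With no assumption, every hidden Markov input within $\epsilon$ of this capacity has $\exp(\epsilon^{-\Omega(1)})$ states. For lossy compression we obtain an equivalence: every finite-state source can be compressed within $\epsilon$ of its rate-distortion function by circuits of size $\mathrm{poly}(1/\epsilon)$ if and only if $\mathsf{PSPACE}\subseteq\mathsf{P/poly}$.

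## I. Introduction

Many channels and sources have memory. A recording channel mixes neighboring symbols, a modulation code forbids certain patterns, and a sample of a signal depends on the samples before it. In this paper we ask whether the Shannon limit of such a system can be approached as cheaply as that of a memoryless one. Under standard complexity assumptions the answer is no, even when the memory is a single symbol.

Cost is measured against the gap $\epsilon$ between the rate of a code and the Shannon limit. Classical concatenation reaches any gap, at a cost exponential in a power of $1/\epsilon$. Polar codes [1] reduced this to a polynomial in $1/\epsilon$. This *polynomial gap* was proved for symmetric binary-input channels in [2], [3] and for all discrete memoryless channels in [4]. For lossy compression, see [5], [6].

Much of the theory has been carried over to memory. Şaşoğlu and Tal [7] proved polarization for a class of mixing processes. Shuval and Tal [8] showed that under finite-state memory both the low-entropy and the high-entropy sets polarize fast. The latter set is the one needed for shaped inputs and for lossy compression. The decoder of [9] has complexity polynomial in the number of states. Guruswami, Nakkiran, and Sudan [10] obtained a polynomial gap for additive Markov noise, where the uniform input is optimal. Recently, Reed–Muller codes were shown to achieve the uniform-input rate of finite-state channels [11].

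These results fix the joint law of input and output in advance. To approach capacity one must also choose the input process, and to approach a rate-distortion function one must choose a test channel. Markov inputs of growing order suffice for intersymbol interference [12], but the number of states is exponential in the order. To our knowledge it has remained open whether some better choice, or some other family of codes, always gives a polynomial gap.

We settle this question with three results.

- There is a fixed channel with one symbol of interference on which a polynomial gap would collapse the polynomial hierarchy (Theorem 8). Only the encoder is required to be efficient.
- On the same channel, a hidden Markov input within $\epsilon$ of capacity needs $2^{\epsilon^{-\Omega(1)}}$ states (Theorem 8). This bound is unconditional, and it applies to every scheme built from the processes of [8].
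- All finite-state sources have a polynomial gap if and only if $\mathsf{PSPACE}\subseteq\mathsf{P/poly}$. One fixed Markov source is already hard (Theorem 9).

Earlier negative results concern computing the capacity of a channel that is given as input. This is impossible for general finite-state channels [13], [14], and it is PSPACE-hard for Markov channels with feedback [15]. The channels of [13] have long-term memory, and its authors ask how the time scale of memory affects the difficulty. Our channel is fixed, its memory is one symbol, and its capacity is a known integer. The hard task is to encode. The idea of hiding a hard problem in the precision demanded of one translation-invariant system comes from Hamiltonian complexity [16]–[18].

The proof rests on the fact that a good code must make the channel output nearly uniform. We let each Fourier coefficient of the output record the flow through one configuration of a machine. Uniformity then says that flow is conserved, and this forces the encoder to act as the prover in the interactive proof for PSPACE [19], [20]. Computations of all sizes overlap on the same line, and the main difficulty is to show that they can nevertheless produce an *exactly* uniform output. Section III collects the tools, Section IV gives the construction, and Section V applies it to channels and sources.

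## II. Notation

Logarithms are to base 2. We write $[M]=\{1,\dots,M\}$ and $y_i^j=(y_i,\dots,y_j)$. The $N$-fold product of a law $Q$ is $Q^N$. Distance between laws is total variation. Densities of $\pm1$-valued variables are taken with respect to the uniform law.

For a polynomial $F$, we denote by $\langle F\rangle$ what remains after deleting every monomial that has a repeated variable. The map $F\mapsto\langle F\rangle$ is linear.

A *hidden Markov process* is a stationary process emitted along the transitions of a finite, irreducible, aperiodic Markov chain, as in [8]. Given the state at one time, its past and future are independent.

The classes $\mathsf{P/poly}$ and $\mathsf{P^{NP}/poly}$ consist of the languages with polynomial-size circuits, without and with SAT gates. If $\mathsf{PSPACE}\subseteq\mathsf{P^{NP}/poly}$, the polynomial hierarchy collapses to its third level, by the relativized Karp–Lipton theorem. Bounded-error randomized circuits can be made deterministic with polynomial overhead. See [21] for this background.

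Constants in $O(\cdot)$ depend only on the fixed channel, source, or machine.

## III. The Toolbox

### A. Codes and Their Cost

A *channel with one symbol of interference* is a kernel $W(y_u|x_{u-1},x_u)$ on finite alphabets, with independent noise at different times and with $x_0$ fixed. It is an indecomposable finite-state channel, so its capacity is $C=\lim_N\frac1N\max I(X_1^N;Y_1^N)$ [22, Theorems 4.6.4 and 5.9.2].

**Definition 1 (Channel code).** An *$\epsilon$-code* has length $N\ge1/\epsilon$, rate at least $C-\epsilon$, and average error probability at most $\epsilon$. Its *cost* is the size of the Boolean circuit that encodes. This circuit may use uniform random bits, which may be shared with the decoder. The decoder is unrestricted.

A *finite-state source* is a hidden Markov process $U$ with rational parameters, together with a single-letter distortion measure taking rational values in $[0,1]$. For an attainable level $D$, let $R_\ell(D)$ be the minimum of $I(U_1^\ell;\hat U_1^\ell)/\ell$ subject to expected distortion at most $D$ per letter. The rate-distortion function is $R(D)=\lim_\ell R_\ell(D)$.

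**Definition 2 (Source code).** An *$\epsilon$-code at level $D$* has length $N\ge1/\epsilon$, rate at most $R(D)+\epsilon$, and expected distortion at most $D+\epsilon$ per letter. Its *cost* is the total size of the circuits that compress and decompress.

A channel or source *has a polynomial gap* if, for all small $\epsilon$, it has an $\epsilon$-code of cost $\epsilon^{-O(1)}$. The time spent designing the code is not counted.

### B. Verifiers

**Definition 3 (Verifier).** A *verifier* is a nondeterministic Turing machine with input $(A,b)\in\{0,1\}^n\times\{0,1\}$ and $O(\log n)$ work space. It has $n^q$ uniform coins, for an integer constant $q\ge1$, which are initially hidden. An instruction *reveal* uncovers the next coin, and a counter records how many are uncovered. Uncovered coins may be read at any time. A clock stops the machine after polynomially many steps, whatever the reads return.

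The nondeterministic choices are made by a prover who knows the input and the uncovered coins. The verifier *certifies* $f$ if the best prover is accepted with probability 1 when $b=f(A)$, and with probability at most $1/2$ otherwise.

The next two lemmas are forms of known results, from [19], [20] and from [23] respectively. Their proofs are in Appendix A.

**Lemma 1.** *Every Boolean function in $\mathsf{PSPACE}$ is certified by a verifier.*

**Lemma 2.** *There is a Boolean function $f\in\mathsf{PSPACE}$, defined on strings of length $n=2^k$, with the following properties.*

1. *For even $k$, $f$ is the inner product modulo 2 of the two halves of its input.*
2. *Suppose that for all large odd $k$, a circuit of size $n^{O(1)}$ agrees with $f$ on all but a fraction $1/(8n)$ of the inputs. Then $\mathsf{PSPACE}\subseteq\mathsf{P/poly}$. If the circuits have SAT gates, then $\mathsf{PSPACE}\subseteq\mathsf{P^{NP}/poly}$.*

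### C. Random Families of Disjoint Sets

The following lemma turns a signed expansion into a mixture. It is a version of Shearer's construction [24]; see also [25]. A *packing* of a finite set $\Omega$ is a family of pairwise disjoint nonempty subsets.

**Lemma 3.** *Let $c_\Lambda\ge0$ be given for the nonempty sets $\Lambda\subseteq\Omega$. Assume that $\sum_{\Lambda\ni\omega}c_\Lambda2^{|\Lambda|}\le1$ for every $\omega\in\Omega$. Then there is a random packing $\mathcal F$, using only sets with $c_\Lambda>0$, such that for any functions $D_\Lambda$,*

$$
\mathbb E\prod_{\Lambda\in\mathcal F}D_\Lambda=\sum_{\text{packings }F}\ \prod_{\Lambda\in F}c_\Lambda(D_\Lambda-1).\tag{1}
$$

*Proof.* For $\Omega'\subseteq\Omega$, let $\Xi(\Omega')$ be the sum of $\prod_{\Lambda\in F}(-c_\Lambda)$ over all packings $F$ of $\Omega'$. We claim that $\Xi(\Omega')\ge\frac12\Xi(\Omega'\setminus\omega)>0$ for $\omega\in\Omega'$. We have $\Xi(\emptyset)=1$, and by induction on $|\Omega'|$,

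$$
\Xi(\Omega')=\Xi(\Omega'\setminus\omega)-\sum_{\omega\in\Lambda\subseteq\Omega'}c_\Lambda\,\Xi(\Omega'\setminus\Lambda)\ \ge\ \Xi(\Omega'\setminus\omega)\Big(1-\sum_{\Lambda\ni\omega}c_\Lambda2^{|\Lambda|-1}\Big).
$$

This proves the claim. When the right side of (1) is expanded, the coefficient of $\prod_{\Lambda\in F}D_\Lambda$ is $\Xi(\Omega\setminus\bigcup F)\prod_{\Lambda\in F}c_\Lambda$, which is nonnegative. Setting every $D_\Lambda=1$ shows that these coefficients sum to 1. They are the law of $\mathcal F$. ∎

## IV. Mixtures of Product Laws

### A. The Main Proposition

A *law graph* is a finite directed graph in which each edge $x$ carries a law $P_x$ on a finite alphabet $\mathcal Z$. The *output* of a string of edges $x_1^N$ is a sample from $P_{x_1}\times\dots\times P_{x_N}$. The string is a *path* if each edge begins where the previous one ends.

In our graph, every symbol of $\mathcal Z$ has a distinguished bit $\alpha$, which is constant under each $P_x$. Thus each edge has an $\alpha$-bit too.

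**Proposition 4.** *Let $f$ be as in Lemma 2. There are a law graph $\mathcal G$, a strictly positive law $Q$ on $\mathcal Z$ under which $\alpha$ is unbiased, and a constant $c_1$, such that all probabilities are dyadic rationals and the following hold.*

1. *For every $N$ there is a random path of length $N$ whose output has law exactly $Q^N$.*

2. *Let $k$ be large, $n=2^k$, and $\gamma=2^{-c_1k}$. There are lengths $L_0,L$ with $L_0+n\le L\le1/\gamma$, and two events $E_0,E_1$ with the property below. The events depend on the first $L_0$ edges of a string and are decidable in time $2^{O(k)}$.*

   *Let $X_1^L$ be a random string of edges that fails to be a path with probability at most $\eta$, and whose output is within $\eta$ of $Q^L$. Let $F_b(A)$ be the probability that $E_b$ occurs and the $\alpha$-bits of $X_{L_0+1}^{L_0+n}$ equal $A$. Then for every $\mathcal B\subseteq\{0,1\}^n$,*

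$$
\sum_{A\in\mathcal B}\big(F_{f(A)}(A)-2F_{1-f(A)}(A)\big)\ \ge\ \gamma\,\frac{|\mathcal B|}{2^n}-\frac\eta\gamma.\tag{2}
$$

In words, $Q^N$ is a mixture of path outputs, but any mixture close to it reveals $f$. The rest of this section proves the proposition.

### B. Rewriting Machines

Each position $u\in\mathbb Z$ holds three *data bits*: two *static bits* $\alpha_u,\beta_u$ and a *coin* $r_u$. A pair $\{u,u+1\}$ is a *bond*. An *arrow* is a bond together with a direction, so it points at one end of the bond.

Let $\Gamma$ be a finite set of letters. Each letter has a left port and a right port, and each port is $\leftarrow$, $\rightarrow$, or *closed*. Exactly one letter, $\star$, has both ports closed. A *placed letter* is a pair $(u,a)$ with $a\in\Gamma$. It *claims* the arrows that its open ports put on the two bonds at $u$.

**Definition 4 (Configuration).** A *configuration* places one letter at each position of a finite nonempty interval. Its two outer ports are closed. The facing ports of adjacent letters are open and equal. We identify a configuration with its set of placed letters.

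**Definition 5 (Step).** A *step* is a pair of configurations $(w,w')$ that agree outside one bond, the *pivot*, and satisfy one of the following.

- Both have an arrow on the pivot, and the two arrows are opposite.
- One has an arrow on the pivot, and the other occupies only that end of the pivot at which the arrow points.

The *center* of a step is the leftmost pivot position occupied by both configurations. Their letters there are different, since the ports facing the pivot differ.

**Lemma 5.** *Let $(w,w')$ be a step.*

1. *If $w$ or $w'$ claims an arrow, then both occupy the position at which it points.*
2. *The only configurations contained in $w\cup w'$ are $w$ and $w'$.*

*Proof.* For an arrow on the pivot, item 1 is part of the definition. Any other bond has an end outside the pivot. The letter there is common to $w$ and $w'$, so both carry the arrow and occupy both ends.

For item 2, follow the open ports of a configuration contained in $w\cup w'$. They lead through the common letters to the pivot. Suppose that the configuration contains a pivot letter of $w$. The port of this letter facing the other end of the pivot is either closed or matched only by the letter of $w$ at that end. Hence the configuration is $w$. The case of $w'$ is symmetric. ∎

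A *machine* consists of a set of accepting letters, not containing $\star$, and finitely many *rules*. A rule specifies the old and new contents of a pivot, and a test on the static bits there. It may also do one of two things to the coin at one end of the pivot. It may *read* the coin, in which case it applies only for a specified value. Or it may *blind* the coin, which places no condition on its value. Each rule is either *plain* or *discounted*.

A *move* is a step together with a rule that it matches. A configuration is *accepting* if it contains an accepting letter.

An ordinary Turing machine can be written in this form with constant overhead. The control state is stored in the letter under the head. A transition rewrites a bond at the head and reverses its arrow. End cells are added and removed by steps of the second kind, after first reversing the last arrow if necessary.

### C. The Machine for $f$

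Let $V$ be a verifier that certifies $f$ with $n^q$ coins. For $k\ge1$ put

$$
n=2^k,\qquad K=qk,\qquad T=2^{3K}.
$$

Let $\mathrm{run}_\alpha(u)$ be the number of consecutive ones in $\alpha$ starting at $u$, and define $\mathrm{run}_\beta(u)$ likewise. A position $t$ is *$k$-good* if:

- $\mathrm{run}_\alpha(t)=4K$;
- no $u\in(t,t+T]$ has $\mathrm{run}_\alpha(u)=4K$;
- at least $2^K$ positions $u\in(t,t+T]$ have $\mathrm{run}_\beta(u)=K$.

In this case $t$ *owns* the coins at the first $2^K$ of the latter positions. The *instance* of $t$ is $A=\alpha_{t+2T+1}^{t+2T+n}$.

No coin has two owners. Indeed, $\mathrm{run}_\beta$ determines $k$, and two $k$-good positions are more than $T$ apart.

Started from $\star$ at position $t$, the machine does the following.

1. It extends its configuration to the right along the run of ones of $\alpha$ at $t$. This takes $j=\mathrm{run}_\alpha(t)$ moves, all discounted. No other move is discounted.
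2. Using $O(j+1)$ cells, it decides whether $t$ is $k$-good for some $k$. If not, it accepts.
3. It enters a *guess configuration*, which begins at $t$ and otherwise depends only on $k$. Two moves leave this configuration, one for each $b\in\{0,1\}$.
4. It simulates $V$ on $(A,b)$, using the coins owned by $t$. To reveal a coin, it goes to that coin and makes a move that blinds it; no other move is then available. It accepts if $V$ accepts, and otherwise stops with no move available.

The machine reaches distant data by shifting its whole configuration one cell at a time, keeping its offset from $t$ in a counter. Before the guess it is deterministic and touches no coin. It never writes $\star$, and accepting configurations have no moves.

By the space and time bounds on $V$, there is an integer $c$ with the following property. In any run, whatever the reads return, let $d$ be the number of discounted moves made before the $i$th configuration. Then

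$$
i\le2^{c(d+1)},\quad\text{and configurations } i \text{ and } i+1 \text{ have length at most } c(d+1).\tag{3}
$$

We give a plain move the weight $p=1/2$ and a discounted move the weight $p=1-2^{-9c-1}$. The ratio $(1-p)/p$ is 1 for a plain move. For a discounted move we call it $\theta$. Thus $\theta\le2^{-9c}$. We also set $\delta=2^{-9c-6}$.

### D. The Law Graph

Let $\mathcal Z=\{0,1\}^3\times\{\pm1\}^\Gamma$. The symbol at position $u$ consists of the data bits and one variable $z_{u,a}$ for each letter $a$. Under $Q$ all these coordinates are independent and unbiased, except that $\mathbb Ez_{u,\star}=\delta$. For a set $v$ of placed letters, write $z_v=\prod_{(u,a)\in v}z_{u,a}$.

A set $v$ of placed letters is *free* if its positions form an interval, and no configuration can be formed from those letters of $v$ that are alone at their positions.

A *piece* is a law on finitely many of the variables $z$ that is a product over positions. It claims the arrows that its letters claim. There are two kinds.

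**Move pieces.** Take a move $(w,w')$ of weight $p$. Assign a sign to each letter of $w\cup w'$, with product $+1$ over $w$ and $-1$ over $w'$. Every variable off the center equals its sign. At the center, with probability $p$ the variable of $w$ equals its sign and that of $w'$ is uniform. With probability $1-p$ the roles are exchanged. Put
$$g=p\,z_w-(1-p)\,z_{w'}.$$

**Tie pieces.** Take either a free set $v$ and any sign $s$, or an accepting configuration $v$ and $s=+1$. Assign a sign to each position of $v$, with product $s$. At each position, the variables of $v$ are uniform subject to their product being the assigned sign. Put
$$g=s\,z_v.$$

**Definition 6 (Layout).** A *layout* on a finite interval consists of static bits, coins in $\{0,1,?\}$, and pieces lying in the interval. No two pieces share a variable or an arrow. For every move piece, the static test of its rule holds, a coin that it reads has the specified value, and a coin that it blinds is "?".

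The *output* of a layout copies the data, replacing each "?" by a fresh uniform bit. It draws the pieces independently and makes all other variables uniform. This law is a product over positions.

We describe a layout by listing, at each position, the data and the local part of each piece: its letters, its signs, its rule if any, and how it continues. At most $|\Gamma|$ pieces meet a position. A finite automaton can check such a description, because for each piece in progress it need only remember a bounded amount of information. This includes the running products of signs and, for freeness, whether a configuration of lone letters is under way.

Take such an automaton, and delete the states that lie on no accepting computation. Its state diagram is $\mathcal G$, and $P_x$ is the output law at one position, which is determined by the label of $x$. Every layout is described by a path, and every path is part of the description of a layout.

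**Lemma 6.**

1. *If the signs of a piece are chosen uniformly among the admissible ones, the resulting law has density $1+g$.*
2. *Fix a layout and a configuration $v$. Then $\mathbb Ez_v$ is the sum of the coefficients of $z_v$ in the polynomials $g$ of the move pieces and the accepting tie pieces.*

*Proof.* For item 1, expand the density of a move piece. It is a sum over the sets $v\subseteq w\cup w'$ that contain at most one center letter. The term of $v$ is $z_v$ times the product of the signs of $v$, with a further factor $p$ or $1-p$ if $v$ contains a center letter. That product of signs averages to zero unless $v$ is $\emptyset$, $w$, $w'$, or the symmetric difference of $w$ and $w'$. The last contains both center letters, so it does not occur. For a tie piece, only the empty set and the whole set survive the averaging.

For item 2, the mean is zero unless every letter of $v$ belongs to some piece. Adjacent letters of $v$ claim a common arrow, so they must all belong to the same piece.

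If this is a move piece, then $v\in\{w,w'\}$ by Lemma 5, and the means are $p$ and $-(1-p)$. If it is a tie piece, the mean is zero unless every letter of $v$ is alone at its position in that piece. This is impossible for a free set. For an accepting configuration, it forces $v$ to be that configuration. ∎

### E. The Exact Mixture

*Proof of Proposition 4, item 1.* Draw all data bits independently and uniformly. For each $t\in[N]$, run the machine from $\star$ at $t$. If $t$ is good, guess $f(A)$ and follow a prover that is always accepted. Almost surely every run is finite and accepts. The run of $t$ depends on the coins only through those that $t$ owns. Up to and including the move that blinds a coin, it does not depend on that coin.

*Selecting one term from each run.* The *terms* of a run are its moves, followed by its accepting configuration. Let $g_i$ be the polynomial of the $i$th term and $p_i$ its weight, with $p_i=1$ for the last term. Let $d_i$ be the number of discounted moves before it, and put $\lambda_i=\delta\theta^{d_i}/p_i$. The sum of the terms telescopes:

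$$
\sum_i\lambda_ig_i=\delta z_{t,\star}.
$$

Each $t$ independently draws an index $i\ge1$ with probability $1/(i(i+1))$. It *selects* the $i$th term and sets $\kappa_t=i(i+1)\lambda_i$ and $G_t=\kappa_tg_i$. If the run has fewer than $i$ terms, it selects nothing and $G_t=0$. Given the data, the $G_t$ are independent with means $\delta z_{t,\star}$. Therefore

$$
\mathbb E\Big\langle\prod_{t=1}^N(1+G_t)\Big\rangle=\prod_{t=1}^N(1+\delta z_{t,\star}).\tag{4}
$$

Now fix the data and the selections. Let $\Omega_t$ be the set of arrows claimed by the term that $t$ selected. Their bonds form a nonempty interval $J_t$, of $\ell_t$ bonds say. By (3) and $\theta\le2^{-9c}$,

$$
\kappa_t32^{\ell_t}\le4\delta\,\theta^{d_i}i^2\,2^{5c(d_i+1)}\le\frac{4\delta\,2^{9c}}{i^2}=\frac1{16\,i^2}.
$$

The left end of $J_t$ is within distance $i$ of $t$. Hence, for every bond,

$$
\sum_{t:\ J_t\text{ begins at this bond}}\kappa_t32^{\ell_t}\le\frac1{16}\Big(1+\frac{\pi^2}3\Big)<\frac12.\tag{5}
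$$

*Grouping the terms.* Say that $t$ and $t'$ *conflict* if $\Omega_t\cap\Omega_{t'}\ne\emptyset$. Terms that do not conflict have no variable in common, since a common letter would claim a common arrow, and $z_{t,\star}$ is used only by $t$. A *cluster* is a nonempty set $\mathcal K$ of positions that have selected a term and are connected under conflict. For a set of arrows $\Lambda$, put

$$
G_\Lambda=\sum_{\text{clusters }\mathcal K:\ \bigcup_{t\in\mathcal K}\Omega_t=\Lambda}\Big\langle\prod_{t\in\mathcal K}G_t\Big\rangle .
$$

Splitting each subset of $[N]$ into its connected components gives

$$
\Big\langle\prod_t(1+G_t)\Big\rangle=\sum_{\text{packings }F}\ \prod_{\Lambda\in F}G_\Lambda.\tag{6}
$$

We claim that each $G_\Lambda$ is a nonnegative combination of polynomials of pieces whose arrows lie in $\Lambda$. A cluster $\{t\}$ contributes $\kappa_t$ times the polynomial of a move piece or an accepting piece.

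A larger cluster contributes monomials $\pm z_v$, whose coefficients have total absolute value at most $\prod_{t\in\mathcal K}\kappa_t$. Each such $v$ is a disjoint union of configurations $w_t$, one from each term in the cluster. By item 1 of Lemma 5, if $t$ and $t'$ conflict, then $w_t$ and $w_{t'}$ occupy a common position. So the positions of $v$ form an interval, and every $w_t$ has a letter that is not alone at its position.

Suppose that some configuration is formed from lone letters of $v$. Its first letter has a closed left port, so it is the first letter of some $w_t$. If one of its letters belongs to $w_t$ and has an open right port, then $w_t$ occupies the next position, and the lone letter there belongs to $w_t$ too. Thus the configuration is $w_t$, which is a contradiction. Hence $v$ is free, and $\pm z_v$ is the polynomial of a tie piece. This proves the claim.

*From the expansion to a mixture.* By the claim and item 1 of Lemma 6, we can write $G_\Lambda=c_\Lambda(D_\Lambda-1)$. Here $D_\Lambda$ is the density of a mixture of pieces, and $c_\Lambda$ is at most the sum of $\prod_{t\in\mathcal K}\kappa_t$ over the clusters that define $G_\Lambda$.

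The bonds of a cluster form an interval. For a fixed interval $J$ of $\ell$ bonds, (5) gives

$$
\sum_{\mathcal K:\ \bigcup J_t=J}\ \prod_{t\in\mathcal K}\kappa_t\ \le\ 32^{-\ell}\prod_{t:\,J_t\subseteq J}\big(1+\kappa_t32^{\ell_t}\big)\ \le\ 32^{-\ell}e^{\ell/2}\ \le\ 16^{-\ell}.
$$

Such a cluster claims at most $2\ell$ arrows, and a given bond lies in $\ell$ intervals of length $\ell$. So for every arrow $\omega$,

$$
\sum_{\Lambda\ni\omega}c_\Lambda2^{|\Lambda|}\le\sum_{\ell\ge1}\ell\,4^{\ell}16^{-\ell}=\frac49<1.
$$

Draw the packing of Lemma 3, and for each of its sets $\Lambda$ draw a piece from the mixture $D_\Lambda$. These pieces share no arrow and no variable. By (1), (6), and (4), the variables $z$ they produce have density $\prod_{t\le N}(1+\delta z_{t,\star})$ given the data. So data and variables together have law $Q^N$ on $[N]$.

*Blinding the coins.* To obtain a layout, replace by "?" each coin that is blinded by a move piece. No other piece reads that coin, because only its owner touches it and the owner selected a single term. The remaining conditions of Definition 6 hold because the selected moves come from actual runs.

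It remains to show that this replacement does not change the output law. The pieces are generated from the selections alone. A collection of pieces that blinds $r_u$ can arise only if the owner of $r_u$ selected that blinding move. The probability of this selection, with any given value of $\kappa_t$, does not depend on $r_u$. Neither does the run of any other position.

Hence the conditional probability of the collection, given the data, does not depend on the coins that it blinds. Redrawing those coins therefore preserves the joint law of data and pieces. The part of the layout's description that lies in $[N]$ is the required path. ∎

### F. Approximate Mixtures

*Proof of Proposition 4, item 2.* Set $t=T$, $L_0=3T$, and $L=5T$. The instance of $t$ occupies positions $L_0+1,\dots,L_0+n$. Whether $t$ is $k$-good depends only on the static bits up to $L_0$. Let $E_b$ be the event that $t$ is $k$-good and that the string contains a path describing a move piece for guess $b$ at $t$.

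Under $Q^L$, we have $\mathrm{run}_\alpha(t)=4K$ with probability $2^{-4K-1}$. Given this, the second condition for goodness fails with probability at most $T2^{-4K-1}=2^{-K-1}$. For the third condition, split $(t,t+T]$ into stretches of length $K+1$. Each begins with a $\beta$-run of length $K$ with probability $2^{-K-1}$, independently, and the expected number of successes is much larger than $2^K$. So for large $k$, position $t$ is $k$-good with probability at least $2^{-4K-2}$, independently of its instance.

*A test function.* We define $\Phi=\sum_w\varphi_wz_w$, where the sum is over configurations and each $\varphi_w$ is a function of the data. All $\varphi_w$ vanish unless $t$ is $k$-good and its instance $A$ lies in $\mathcal B$.

In that case, let $\mathcal R$ be the set of configurations reachable from $\star$ at $t$ when reads may return anything. For large $k$ they lie strictly inside $[L]$, and $|\mathcal R|=2^{O(k)}$. Put $\varphi_w=0$ for $w\notin\mathcal R$.

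For $w\in\mathcal R$ after the guess, define $\rho_w(r)$ by backward induction:

- if $w$ is accepting, $\rho_w=0$;
- if the move $(w,w')$ blinds $r_u$, then $\rho_w$ is the average of $\rho_{w'}$ over $r_u$;
- otherwise $\rho_w(r)$ is the minimum of $\rho_{w'}(r)$ over the moves that apply under $r$, and is 1 if there are none.

Thus $\rho_w$ depends only on the coins already revealed, and it is the least probability of rejection from $w$. In particular, it is 0 just after the guess $f(A)$ and at least $1/2$ just after the other guess.

Set $\varphi_w=6\rho_w$ after the guess. At or before the guess configuration, set $\varphi_w=\theta^e$, where $e$ is the number of discounted moves still to be made. Then $|\Phi|\le2^{O(k)}$.

*Its mean under $Q^L$.* The only configuration in $\mathcal R$ with $\mathbb Ez_w\ne0$ is the initial one. Hence

$$
\mathbb E_{Q^L}\Phi\ \ge\ \delta\,\theta^{4K}\,2^{-4K-2}\,\frac{|\mathcal B|}{2^n}.\tag{7}
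$$

*Its mean under a path.* Fix a path $x$ for which $t$ is $k$-good and $A\in\mathcal B$, and extend it to a layout. The output coins are independent of the variables $z$. Accepting configurations have $\varphi_w=0$. So by item 2 of Lemma 6,

$$
\mathbb E[\Phi\,|\,x]=\sum_{\text{move pieces }(w,w')}\mathbb E\big[p\,\varphi_w-(1-p)\,\varphi_{w'}\,\big|\,x\big].
$$

We bound each summand.

- If $w\notin\mathcal R$, it is at most 0.
- If $w$ precedes the guess configuration, it is 0 by the definition of $\theta$.
- If $w$ follows the guess and the move blinds no coin, then the move applies under the output coins. So $\rho_w\le\rho_{w'}$, and the summand is at most 0.
- If $w$ follows the guess and the move blinds $r_u$, then the output coin $r_u$ is uniform and independent of the others. The summand is 0.
- If the move is a guess, the summand is $\frac12(1-6\rho_{w'})$. This is $\frac12$ for the guess $f(A)$ and at most $-1$ for the other guess.

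Strings that are not paths have total probability at most $\eta$. Averaging over $X_1^L$ gives

$$
\mathbb E\Phi\le\sum_{A\in\mathcal B}\Big(\tfrac12F_{f(A)}(A)-F_{1-f(A)}(A)\Big)+2^{O(k)}\eta.
$$

The output is within $\eta$ of $Q^L$, so $\mathbb E\Phi\ge\mathbb E_{Q^L}\Phi-2^{O(k)}\eta$. Together with (7), this proves (2) for a sufficiently large $c_1$. ∎

## V. Hardness for Channels and Sources

### A. The Sampling Channel

We first convert $\mathcal G$ into a form in which all inputs are equally noisy and the target law is uniform.

Let $M\ge2$ be a power of two such that all probabilities in Proposition 4 are multiples of $1/M$. Fix a map $\zeta:[M]\to\mathcal Z$ that carries the uniform law to $Q$. Call a list $\sigma\in[M]^M$ *admissible for $x$* if $\zeta(\sigma_h)$ has law $P_x$ when $h$ is uniform on $[M]$. Replace each edge $x$ of $\mathcal G$ by parallel edges $(x,\sigma)$, one for each admissible list. Let $\mathcal X$ be the new edge set and $\mathcal V$ the vertex set.

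The *sampling channel* is the memoryless channel that maps $(x,\sigma)\in\mathcal X$ to $(h,\sigma_h)\in[M]^2$, with $h$ uniform. Applying $\zeta$ to the second coordinate of its output gives the output of $x$ in the sense of Section IV.

**Lemma 7.** *For every $N$ there is a random path in $\mathcal X^N$ whose output through the sampling channel is uniform on $([M]^2)^N$.*

*Proof.* Take the path of Proposition 4 and choose the admissible lists uniformly and independently. Admissibility is preserved by permuting the entries of a list. It is also preserved by replacing an entry with another that has the same image under $\zeta$. So $\sigma_h$ is independent of $h$, and it is uniform on its fiber given $\zeta(\sigma_h)$. The images under $\zeta$ have law $Q^N$, and the lemma follows. ∎

### B. Channels

There is a *mismatch* at time $u$ if the edge $x_u\in\mathcal X$ does not begin where $x_{u-1}$ ends. Let $W$ act as the sampling channel when there is no mismatch, and output a uniform element of $[M]^2$ when there is one. This is a channel with one symbol of interference.

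**Theorem 8.** *The capacity of $W$ is $C=\log M$. Moreover:*

1. *If $W$ has a polynomial gap, then $\mathsf{PSPACE}\subseteq\mathsf{P^{NP}/poly}$, and the polynomial hierarchy collapses to its third level.*
2. *There is a constant $c_0>0$ such that, for all small $\epsilon$, every hidden Markov input with information rate at least $C-\epsilon$ has at least $2^{\epsilon^{-c_0}}$ states.*

*Proof.* Let $\nu$ be the expected number of mismatches. Then $H(Y_1^N|X_1^N)=(N+\nu)\log M$, so

$$
I(X_1^N;Y_1^N)=N\log M-D(P_{Y_1^N}\,\|\,\mathrm{Unif})-\nu\log M.\tag{8}
$$

The path of Lemma 7 can have a mismatch only at time 1, and so attains $N\log M-O(1)$. Thus $C=\log M$.

Suppose that $I(X_1^N;Y_1^N)\ge N(C-O(\epsilon))$ and $N\ge L$. Divide $[N]$ into $\lfloor N/L\rfloor$ disjoint windows of length $L$. Divergence from a product law is superadditive. So by (8), in some window the divergence of the output from uniform and the expected number of mismatches are both $O(\epsilon L)$.

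By Pinsker's inequality, the inputs in this window satisfy the hypothesis of Proposition 4 with $\eta=O(\sqrt{\epsilon L})$. Hence there is a constant $c_2\ge c_1$ such that

$$
\epsilon\le2^{-c_2k}\quad\text{implies}\quad\eta\le\frac{\gamma^2}{48\,n}.\tag{9}
$$

*Item 1.* Let $k$ be large and odd. Take an $\epsilon$-code with $\epsilon=2^{-c_2k}$ and cost $2^{O(k)}$. Its length is at least $1/\epsilon\ge L$. Fano's inequality, conditioned on the shared random bits, gives $I(X_1^N;Y_1^N)\ge N(C-O(\epsilon))$. Fix a window as above, and let

$$
\mathcal B=\{A:\ F_{f(A)}(A)\le2F_{1-f(A)}(A)\}.
$$

By (2) and (9), $|\mathcal B|/2^n\le\eta/\gamma^2\le1/(8n)$.

The number $F_b(A)$ is the fraction of encoder inputs accepted by a circuit of size $2^{O(k)}$, which is easily built from $A$ and $b$. By Stockmeyer's theorem [26], such a fraction can be estimated within a factor $1.1$ in randomized polynomial time with a SAT oracle. For $A\notin\mathcal B$, the larger of the two estimates identifies $f(A)$. Lemma 2 completes the proof of item 1.

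*Item 2.* Let $k$ be the largest even integer with $\epsilon\le2^{-c_2k}$, so that $n\ge\frac14\epsilon^{-1/c_2}$. For large $N$ we have $I(X_1^N;Y_1^N)\ge N(C-2\epsilon)$, and we fix a window as above. Write $A=(A',A'')$ for the two halves of the instance. Then (2), with $\mathcal B=\{0,1\}^n$, gives

$$
\sum_{A',A''}(-1)^{A'\cdot A''}\big(F_0(A',A'')-F_1(A',A'')\big)\ge\gamma/2.\tag{10}
$$

Let $S\in\mathcal S$ be the state of the input process at the time between the two halves. The events $E_b$ and the half $A'$ are determined before this time, and $A''$ after it. Therefore $F_0-F_1=\sum_s\phi_s(A')\chi_s(A'')$, where

$$
\phi_s(A')=\Pr(S=s,A',E_0)-\Pr(S=s,A',E_1),\qquad\chi_s(A'')=\Pr(A''\,|\,S=s).
$$

Each half is within $\eta$ of uniform. So its values of probability greater than $2^{1-n/2}$ have total probability at most $2\eta$. Deleting these values, for both halves, changes the left side of (10) by at most $4\eta$. On the remaining values,

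$$
\|\phi_s\|_2^2\le2^{1-n/2}\Pr(S=s),\qquad\|\chi_s\|_2^2\le\frac{2^{1-n/2}}{\Pr(S=s)}.
$$

The matrix with entries $(-1)^{A'\cdot A''}$ has operator norm $2^{n/4}$. Hence each state contributes at most $2^{1-n/4}$ to (10), and

$$
|\mathcal S|\ge(\gamma/2-4\eta)\,2^{n/4-1}\ge2^{n/5}
$$

for large $k$. Item 2 follows with $c_0=1/(2c_2)$. ∎

**Remark 1.** The same proof applies to the memoryless sampling channel with inputs constrained to be paths. So the theorem also holds for an input-constrained memoryless channel whose constraint forbids only pairs of adjacent symbols.

### C. Sources

Let the $Y_u$ be uniform on $[M]^2$ and the $\mu_u$ uniform on $\{0,1\}^{\mathcal V}$, all independent. Write $h_u$ for the first coordinate of $Y_u$. The source is

$$
U_u=(\mu_{u-1},Y_u,\mu_u),
$$

which is an irreducible aperiodic Markov chain.

A reproduction letter is a triple $(\mu',(x,\sigma),\mu'')$, with $(x,\sigma)\in\mathcal X$ and $\mu',\mu''\in\{0,1\}^{\mathcal V}$. Its distortion from $U_u$ is 0 if the following three conditions hold, and is 1 otherwise.

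- $Y_u=(h_u,\sigma_{h_u})$.
- $\mu'$ agrees with $\mu_{u-1}$, except possibly at the vertex where $x$ begins.
- $\mu''$ agrees with $\mu_u$, except possibly at the vertex where $x$ ends.

**Theorem 9.** *The following are equivalent.*

1. *$\mathsf{PSPACE}\subseteq\mathsf{P/poly}$.*
2. *Every finite-state source has a polynomial gap at every attainable distortion level.*
3. *The Markov source $U$ has a polynomial gap at level $D=0$.*

*Proof.* We show in Appendix B that item 1 implies item 2. Item 3 is a special case of item 2. It remains to derive item 1 from item 3.

First we bound $R(0)$. Couple $Y_1^N$ with the path of Lemma 7. Let $\mu'$ and $\mu''$ be the true vectors, with the exempt coordinates set to 0. The distortion is zero. Given the reproduction, the $N$ indices $h_u$ and the $N+1$ exempt bits are uniform. Since $H(U_1^N)=2N\log M+(N+1)|\mathcal V|$, we obtain

$$
R(0)\le\log M+|\mathcal V|-1.
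$$

Now take an $\epsilon$-code at level 0. Denote its reproduction by $\hat U$, and the edges in $\hat U$ by $X_1^N$. The bound on its rate gives

$$
H(U_1^N|\hat U)\ge N(\log M+1-\epsilon).\tag{11}
$$

Let $\Delta$ list the positions with nonzero distortion and the source letters there. Then $H(\Delta)=O(N\epsilon\log\frac1\epsilon)$.

Given $\hat U$, $\Delta$, and $h_1^N$, every $Y_u$ is determined and every $\mu_u$ is known up to one bit. If there is a mismatch at time $u+1$, the two exempt vertices differ and $\mu_u$ is known entirely. So, with $\nu$ the expected number of mismatches at times $2,\dots,N$,

$$
H(U_1^N|\hat U)\le H(h_1^N|\hat U)+H(\Delta)+N+1-\nu.
$$

Comparing this with (11) gives

$$
I(h_1^N;\hat U)+\nu=O\big(N\epsilon\log\tfrac1\epsilon\big).
$$

The $h_u$ are independent, so this mutual information is at least the sum of its counterparts over disjoint windows. Hence, in some window of length $L$, three quantities are all $O(L\epsilon\log\frac1\epsilon)$: the mutual information between the indices and $\hat U$, the expected number of mismatches, and the expected total distortion.

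By Pinsker's inequality, the indices in this window are nearly independent of the edges. Passing the edges through the sampling channel therefore gives nearly the law of $(h_u,\sigma_{u,h_u})_u$. In the absence of distortion, this string is the uniform string $(Y_u)_u$. So the hypothesis of Proposition 4 holds, with $\eta=O\big(\sqrt{L\epsilon\log(1/\epsilon)}\big)$. We may also assume that $\eta$ bounds the probability of any distortion in the window.

Let $k$ be large and odd. Choose $\epsilon=2^{-O(k)}$ so small that $\eta\le\gamma^2/(48n)$, and take a code of cost $2^{O(k)}$.

Apply $\zeta$ to the second coordinates of the $Y_u$ at the $n$ instance positions, and let $\tilde A$ be the resulting $\alpha$-bits. Then $\tilde A$ is uniform. It equals the instance carried by the edges unless there is distortion in the window. Define

$$
\mathcal B=\Big\{A:\ \Pr(E_{f(A)}|\tilde A=A)-\Pr(E_{1-f(A)}|\tilde A=A)<\gamma/2\Big\}.
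$$

The left side of (2) is at most $\frac\gamma2|\mathcal B|2^{-n}+2\eta$. Thus $|\mathcal B|/2^n\le6\eta/\gamma^2\le1/(8n)$.

Given $A$, sample the source conditioned on $\tilde A=A$, compress, decompress, and record which of $E_0,E_1$ occurs. For $A\notin\mathcal B$, after $O(\gamma^{-2})$ repetitions the more frequent event identifies $f(A)$ with probability at least $2/3$. This gives circuits of size $2^{O(k)}$ without oracle gates, and Lemma 2 yields item 1. ∎

**Remark 2.** The alphabets above are large, and the construction uses transitions of probability zero. Accordingly, the hard distortion level is the least attainable one. We do not know whether a polynomial gap always exists for strictly positive channels, or at interior distortion levels. Nor do our results decide the question for particular channels, such as a runlength-limited binary symmetric channel.

## Appendix A: Auxiliary Proofs for Section III

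*Proof of Lemma 1.* We run Shen's version [20] of Shamir's protocol [19] on a formula of bounded degree, and check that it needs little space.

The statement $f(A)=b$ reduces in logarithmic space to a quantified formula in conjunctive normal form. Replace the occurrences of each variable by innermost existential copies, linked to it by a chain of equivalences. Then each variable occurs at most five times. The verifier recomputes parts of this formula as it needs them.

Work over a field of characteristic 2. Let $\Psi_0$ be the product of the polynomials of the clauses. It has degree at most 5 in each variable. Form $\Psi_1,\dots,\Psi_m$ by applying the following operators, where $\Psi|_0$ and $\Psi|_1$ denote substitution for a variable $y$:

$$
\mathsf L_y\Psi=(1-y)\Psi|_0+y\Psi|_1,\qquad\forall_y\Psi=\Psi|_0\Psi|_1,\qquad\exists_y\Psi=1-(1-\Psi|_0)(1-\Psi|_1).
$$

First apply $\mathsf L_y$ for every variable. Then apply the quantifiers from the inside out, following each by $\mathsf L_y$ for every remaining variable. All individual degrees stay at most 5, the number $m$ is polynomial in $n$, and $\Psi_m$ is the truth value of the formula. Choose the field to have size between $10m$ and $20m$. An irreducible polynomial for it can be found by exhaustive search.

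The verifier starts with the claim $\Psi_m=1$ and works backward. Suppose that it holds a claim about the value of $\Psi_i$ at the current point, and that the $i$th operator acts on $y$. The prover supplies a univariate polynomial of degree at most 5, purportedly $\Psi_{i-1}$ as a function of $y$. The verifier checks it against the claim. It then reveals a fresh field element as the new value of $y$, and evaluates the supplied polynomial there to obtain the next claim. The final claim, about $\Psi_0$, is checked clause by clause.

An honest prover is always accepted. A false claim becomes true in a given round with probability at most $5/(10m)$, so a false statement is accepted with probability at most $1/2$.

The current point is never stored. Each of its coordinates is the latest field element revealed for that variable, and its address among the coins is determined by the round number. So the verifier keeps only a constant number of field elements and counters. ∎

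*Proof of Lemma 2.* For even $k$, define $f$ by item 1. For odd $k$, let $\mathbb F$ be the field of size $n=2^k$, and note that its trace satisfies $\mathrm{Tr}(1)=1$. Put $m=\lfloor n/k\rfloor-1$. Let $\Psi:\mathbb F^m\to\mathbb F$ be the multilinear extension of the indicator, on $\{0,1\}^m$, of a paddable PSPACE-complete language. Read the input as a pair $(y,e)\in\mathbb F^m\times\mathbb F$, ignoring leftover bits, and set

$$
f(y,e)=\mathrm{Tr}\big(e\,\Psi(y)\big).
$$

This function is in $\mathsf{PSPACE}$.

Fix distinct nonzero $\xi_0,\dots,\xi_m\in\mathbb F$. Since $\Psi$ has degree at most $m$, interpolation gives constants $e_0,\dots,e_m$ such that $\Psi(y)=\sum_ie_i\Psi(y+\xi_iy')$ for all $y,y'$. Hence, for Boolean $y$ and any $y'$ and $e'$,

$$
\Psi(y)=\sum_{i=0}^m\big(f(y+\xi_iy',\,e'+e_i)+f(y+\xi_iy',\,e')\big)\pmod 2.
$$

Choose $y'$, $e'$, and the leftover bits uniformly. Each of these at most $2n$ queries is then uniform. So a circuit that errs on a fraction $1/(8n)$ of the inputs answers all of them correctly with probability at least $3/4$. Derandomization and padding give polynomial-size circuits for the complete language. The argument is unchanged if the circuits have SAT gates. ∎

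## Appendix B: Auxiliary Proof for Section V

We prove that item 1 of Theorem 9 implies item 2. Fix a finite-state source with state set $\mathcal S$, and an attainable level $D$. It suffices to obtain excess rate and excess distortion $O(\epsilon)$.

*Short blocks suffice.* Divide the source into blocks $B_1,\dots,B_j$ of length $\ell$. A state separates each block from the earlier ones, so $I(B_i;B_1^{i-1})\le\log|\mathcal S|$. Hence, for any reproduction,

$$
I(B_1^j;\hat B_1^j)\ge\sum_iI(B_i;\hat B_i)-j\log|\mathcal S|.
$$

By convexity of $R_\ell$, we obtain $R_\ell(D)\le R(D)+\log|\mathcal S|/\ell$. This is the bound of Wyner and Ziv [27].

*A good codebook exists.* Take $\ell=\lceil1/\epsilon\rceil$, $j=2\lceil\epsilon^{-3}\rceil$, and $N=j\ell$. Apply an optimal test channel $P(\hat b|b)$ for $R_\ell(D)$ independently to each block. Let $P'$ be the average of its output law and the uniform law, and put

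$$
\iota=\max\Big\{0,\ \log\frac{P(\hat b|b)}{P'(\hat b)}\Big\}.
$$

Then $0\le\iota\le O(\ell)$ and $\mathbb E\iota\le\ell R_\ell(D)+2$.

Two stretches of the source at distance $\ell$ have joint law at most $1+e^{-\Omega(\ell)}$ times the product of their laws [8, Section IV-B]. So for small $\epsilon$, the joint law of the even blocks is at most twice the product of their laws, and likewise for the odd blocks. Apply Hoeffding's inequality to each family. Except with probability $e^{-\Omega(1/\epsilon)}$, the distortion per letter is at most $D+\epsilon$, and the sum of $\iota$ over the blocks is at most $\tau=N(R(D)+O(\epsilon))$.

Draw $K_0=2^{\lceil\tau+N\epsilon\rceil}$ codewords independently from $(P')^j$. By the standard covering bound [22, Lemma 9.3.1], the probability that none is within distortion $D+\epsilon$ of the source is at most $e^{-\Omega(1/\epsilon)}+\exp(-K_02^{-\tau})$. This is below $N^{-2}$ for small $\epsilon$. Hence some codebook of size $K_0$ misses probability at most $N^{-2}$.

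*A nearly as good codebook is computable in polynomial space.* Fix a rational $D'\in[D+\epsilon,D+2\epsilon]$ with $O(\log\frac1\epsilon)$ bits. Consider the following weighted set-cover problem. The universe consists of the source words of positive probability. Each ball of distortion $D'$ around a reproduction word has weight 1. Each singleton $\{u\}$ has weight $K_0N^2\Pr(U_1^N=u)$. By the previous paragraph, there is a cover of weight at most $2K_0$.

Berger, Rompel, and Shor [28] give a deterministic NC algorithm for weighted set cover whose approximation ratio is logarithmic in the size of the universe. Here it returns a cover of weight $O(NK_0)$. This cover has $O(NK_0)$ balls, and its singletons have total probability $O(1/N)$. The centers of its balls therefore form a codebook of rate $R(D)+O(\epsilon)$ and expected distortion $D+O(\epsilon)$.

The instance has size $2^{O(N)}$, and each of its bits is computable in space $N^{O(1)}$ from $N$, $K_0$, and $D'$. An NC algorithm can be simulated in polylogarithmic space [29], which here is $N^{O(1)}$. So two maps are computable in polynomial space. The first sends a source word to the index of the first chosen ball that contains it, or to a default index. The second sends an index to the center of its ball.

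If $\mathsf{PSPACE}\subseteq\mathsf{P/poly}$, both maps have circuits of size $N^{O(1)}=\epsilon^{-O(1)}$. ∎
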